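\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dv}{div}
\newenvironment{stmt}[1]{\par\medskip\noindent{\bfseries #1.}\ \itshape}{\par\medskip}
\newenvironment{rem}[1]{\par\medskip\noindent{\bfseries #1.}\ }{\par\medskip}
\newenvironment{pf}{\par\noindent{\itshape Proof.}\ }{\hfill$\square$\par\medskip}

\title{On uniform base point freeness\\ on Calabi--Yau threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

By a {\it Calabi--Yau threefold} we mean a complex projective threefold $X$ with
canonical singularities such that $K_X\sim 0$ and $H^1(X,\OO_X)=0$. Let $L$ be a
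nef Cartier divisor on $X$ of Iitaka dimension $\kappa(L)\ge 0$. By the log
abundance theorem \cite{KMM}, some linear system $|mL|$ is free. The problem of
{\it uniform base point freeness} asks whether $m$ can be chosen independently of
$X$ and $L$.

For big $L$ the answer is positive, by Koll\'ar's effective base point free
theorem \cite{Ko93}. For ample $L$ there are small bounds due to Oguiso and
Peternell \cite{OP}, and on a smooth $X$ the system $|4L|$ is free by Fujita's
freeness conjecture, proved for threefolds in \cite{EL} and recently in all
dimensions in \cite{OA}. Birkar \cite{Bi} showed that a bounded multiple of a nef
and big Weil divisor defines a birational map.

These theorems say nothing about divisors which define fibrations. The possible
fibrations were studied by Oguiso \cite{Og}; their general fibres are elliptic
curves, K3 surfaces or abelian surfaces. In the last case
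$L^3=c_2(X)\cdot L=0$, so $\chi(mL)=0$ for every $m$, and Riemann--Roch gives no
bound even for the first multiple of $L$ which has a section. Non-big divisors
are also the case left open in the recent study \cite{GSSW} of the effectivity of
movable divisors. The effective Iitaka theorem for threefold pairs \cite{CHL}
does not apply either. It requires a boundary proportional to $L$ with
coefficients in a prescribed set, and no such boundary is given.

In this paper we solve the problem for all divisors of positive Iitaka dimension.

\begin{stmt}{Theorem 1}
There is a positive integer $m$ such that, for every Calabi--Yau threefold $X$
and every nef Cartier divisor $L$ on $X$ with $\kappa(L)\ge1$, the linear system
$|mL|$ is free.
\end{stmt}

In particular, on a smooth simply connected Calabi--Yau threefold the $m$-th
power of every semiample line bundle is globally generated.

The proof consists in descending a bounded multiple of $L$ to the base of the
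fibration which it defines. Three numbers have to be bounded: the order of $L$ on
the generic fibre, the multiplicities of the fibres, and the local class groups
of the base. The main point is the first of these, for fibrations in abelian
surfaces, where the degree of the polarization is not known in advance. The
argument works for Weil divisors, and so the minimal model program removes the
assumption of nefness:

\begin{stmt}{Theorem 2}
There is a positive integer $m$ such that, for every Calabi--Yau threefold $X$
and every $\QQ$-Cartier Weil divisor $D$ on $X$ with $\kappa(D)\ge1$, the linear
system $|mD|$ is non-empty and defines a map birationally equivalent to the
Iitaka fibration of $D$.
\end{stmt}

The closest earlier results are boundedness theorems for the threefolds
themselves: those of Gross \cite{Gr} and Filipazzi--Hacon--Svaldi \cite{FHS} for
elliptic fibrations, and that of Engel--Filipazzi--Greer--Mauri--Svaldi
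\cite{EFGMS} for abelian fibrations. We do not use these theorems. However, the
idea of combining Zarhin's trick \cite{Za} with a bound on the degree of the
period map, on which Section 2 rests, is used in \cite{EFGMS}, and the finiteness
argument for period maps goes back to Faltings \cite{Fa}.

\begin{rem}{Remark}
We do not obtain a numerical value of $m$, because Section 2 uses a finiteness
argument. We do not prove that a nef divisor has $\kappa\ge0$, and we do not
treat $\kappa=0$, which would require a bound for the torsion of $\Pic(X)$ on all
Calabi--Yau threefolds.

The two conditions on $X$ are needed. On a product of three elliptic curves, add
the pull-back of a point from one factor to the pull-back of a class of order $t$
from another. The resulting nef divisor $L$ has $\kappa(L)=1$, and
$|kL|=\emptyset$ for $0<k<t$. Next, let $S$ be a Halphen surface of index
$t\ge2$. Then $S\times\PP^1$ is regular and carries a klt boundary $B$ with
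$K+B\equiv0$, but the pull-back of $-kK_S$ is not free for $0<k<t$.
\end{rem}

\subsection*{Notations and conventions}
\begin{itemize}
\item[$\sim$, $\sim_\QQ$:] linear and $\QQ$-linear equivalence;
\item[$\Cl(X)$:] the group of Weil divisors modulo linear equivalence;
\item[$X_\eta$, $D_\eta$:] the generic fibre of a fibration and the restriction
of $D$ to it.
\end{itemize}
A {\it divisor} is a Weil divisor with integer coefficients. A {\it fibration} is
a surjective morphism $f:X\to Z$ of normal projective varieties with connected
fibres and $0<\dim Z<\dim X$. A constant is {\it absolute} if it does not depend
on the threefold, the fibration or the divisor. For singularities of pairs we
follow \cite{KM}.

\section*{1. Preliminary results}

We use the following three theorems.

\begin{stmt}{1.1. Theorem \cite{Ko93}}
Let $(Z,B)$ be a projective klt pair of dimension $n$ and $H$ a nef Cartier
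divisor such that $H-(K_Z+B)$ is nef and big. Then $|2(n+2)!\,(n+1)H|$ is free.
\end{stmt}

\begin{stmt}{1.2. Theorem \cite{Bi}}
There is an integer $m_3$ such that, if $X$ is a projective klt threefold with
$K_X\sim_\QQ0$ and $D$ is a nef and big $\QQ$-Cartier divisor on $X$, then $|kD|$
defines a birational map for all $k\ge m_3$.
\end{stmt}

\begin{stmt}{1.3. Theorem \cite{Al}, \cite{AM}}
For every $\varepsilon>0$ there is an integer $\rho(\varepsilon)$ with the
following property. Let $Y$ be a smooth projective surface and $B\ge0$ a
$\QQ$-divisor with $K_Y+B\equiv0$. If all divisors on or over $Y$ have log
discrepancy at least $\varepsilon$ with respect to $(Y,B)$, then the Picard
number of $Y$ is at most $\rho(\varepsilon)$.
\end{stmt}

\begin{stmt}{1.4. Lemma}
Let $D$ be a $\QQ$-Cartier divisor with $\kappa(D)\ge0$ on a Calabi--Yau
threefold $X$.
\begin{itemize}
\item[(i)] If $D$ is nef, then it is semiample.
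\item[(ii)] In general there are a Calabi--Yau threefold $X'$ birational to $X$
and a semiample $\QQ$-Cartier divisor $D'$ on $X'$ such that
$H^0(X,kD)=H^0(X',kD')$ inside $\CC(X)$ for all $k\ge0$.
\end{itemize}
\end{stmt}
\begin{pf}
Choose an effective $\QQ$-divisor $G\sim_\QQ D$ and a small rational
$\varepsilon>0$. The pair $(X,\varepsilon G)$ is klt and
$K_X+\varepsilon G\sim_\QQ\varepsilon D$, so (i) is log abundance \cite{KMM}.

For (ii), pass to a small $\QQ$-factorialization and run the log minimal model
program for this pair. It ends with a threefold $X'$ on which the transform $D'$
of $D$ is nef. On a common resolution we have $p^*D=q^*D'+E$, where $E\ge0$ is
exceptional over $X'$. This gives the equality of the spaces of sections. Let
$\Omega$ generate $H^0(X,K_X)$. The map $X\dashrightarrow X'$ extracts no
divisors, so $\Omega$ has neither zeros nor poles on $X'$. It is regular on a
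resolution. Hence $K_{X'}\sim0$ and $X'$ is canonical. Canonical singularities
are rational, so $H^1(\OO_{X'})=0$. Finally, $D'$ is semiample by (i).
\end{pf}

\begin{stmt}{1.5. Lemma}
Let $f:X\to Z$ be a fibration and $D$ a divisor such that $D\sim_\QQ f^*H$ for a
$\QQ$-Cartier $\QQ$-divisor $H$. Then $D_\eta$ has finite order in
$\Cl(X_\eta)$. If $tD_\eta\sim0$, there is a $\QQ$-divisor $H'\sim_\QQ tH$ such
that $f^*H'$ has integer coefficients and $tD\sim f^*H'$.
\end{stmt}
\begin{pf}
The first assertion is clear. If $tD_\eta\sim0$, then $tD\sim V$, where no
component of $V$ dominates $Z$. For some $k>0$ we have
$kV-f^*(ktH)=\dv(\varphi)$. The function $\varphi$ has no zeros or poles on
$X_\eta$, so $\varphi\in\CC(Z)$. Put $H'=tH+\frac1k\dv_Z(\varphi)$. Then
$f^*H'=V$.
\end{pf}

\begin{stmt}{1.6. Lemma}
Let $f:X\to Z$ be a fibration of a Calabi--Yau threefold, smooth over a dense
open subset $U$ of the smooth locus of $Z$. Then $H^0(U,R^1f_*\QQ)=0$.
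\end{stmt}
\begin{pf}
Take a resolution $\tilde X\to X$ which is an isomorphism over $U$. By the global
invariant cycle theorem \cite[4.1.1]{De}, the group $H^1(\tilde X,\QQ)$ maps onto
$H^0(U,R^1f_*\QQ)$. It is zero because $H^1(\OO_{\tilde X})=H^1(\OO_X)=0$.
\end{pf}

\section*{2. Torsion points of abelian varieties over $\CC(t)$}

Let $A$ be an abelian variety over $K=\CC(t)$. It extends to an abelian scheme
over a dense open set $U\subset\PP^1$. The local monodromies of the first
cohomology of the fibres are quasi-unipotent. Let $u(A)$ be the number of points
of $\PP^1$ at which the monodromy is not unipotent.

Choose a finite cover $\pi:C\to\PP^1$ on which all the local monodromies become
unipotent. Let $\mathcal H$ be the canonical extension to $C$ of the flat bundle
of first cohomology, and $\mathcal F\subset\mathcal H$ the extended Hodge
subbundle. The {\it stable height} of $A$ is
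$$
h(A)=\deg\mathcal F/\deg\pi .
$$
It is non-negative, independent of $\pi$ and additive in products. Both $u(A)$
and $h(A)$ are invariant under isogeny.

\begin{stmt}{2.1. Proposition}
For given $g$, $u$, $h$ there is a positive integer $T(g,u,h)$ with the following
property. Let $A$ be an abelian variety of dimension $g$ over $K$ with
$u(A)\le u$ and $h(A)\le h$. Assume that the monodromy has no non-zero invariants
in the first rational cohomology of a fibre. Then $T(g,u,h)$ kills the torsion
subgroup of $A(K)$.
\end{stmt}
\begin{pf}
Here ``bounded'' means bounded in terms of $g$, $u$, $h$.

{\it Step 1: a principal polarization.} By Zarhin's trick \cite{Za}, the variety
$(A\times A^\vee)^4$ has a principal polarization over $K$. It is isogenous to
$A^8$ and contains $A$. After replacing $(g,h)$ by $(8g,8h)$, we may therefore
assume that $A$ is principally polarized.

{\it Step 2: a cover of bounded genus.} Let $\pi:C\to\PP^1$ be the Galois cover
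defined by the monodromy on $A[3]$, and $\Gamma$ its group. Its degree $d$
divides $d_0=|GL_{2g}(\ZZ/3)|$. The local monodromies on $C$ are quasi-unipotent
and congruent to $1$ modulo $3$, hence unipotent.

Let $M$ be the fine moduli space of principally polarized abelian varieties of
dimension $g$ with a symplectic level $3$ structure. Let $M^*$ be its Satake
compactification and $\lambda$ the ample Hodge line bundle on $M^*$. The
classifying map extends to a morphism $\varphi:C\to M^*$, and
$\varphi^*\lambda=\det\mathcal F$ (see \cite[V.2]{FC}). Thus
$$
\deg\varphi^*\lambda\le d_0h. \eqno(2.1)
$$
Let $\mathcal I$ be the ideal of $M^*\setminus M$, and fix $a=a(g)$ such that
$\mathcal I\otimes\lambda^a$ is globally generated. Some section of this sheaf
does not vanish identically on $\varphi(C)$. By (2.1), the complement of
$C^\circ=\varphi^{-1}(M)$ has at most $ad_0h$ points.

The monodromy is trivial around the points of $C^\circ$. If the monodromy at
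$p\in\PP^1$ is unipotent and non-trivial, it has infinite order, so
$\pi^{-1}(p)$ lies outside $C^\circ$. Consequently $\pi$ has at most $u+ad_0h$
branch points, and the genus of $C$ is at most some bounded number $\gamma$.

{\it Step 3: finitely many groups of coinvariants.} Let $\Lambda$ be the first
integral homology of a fibre of $A$. We claim that the group of coinvariants
$$
Q=\Lambda_{\pi_1(C^\circ)}
$$
belongs to a finite list which depends only on $g$, $u$, $h$.

Embed $C$ in $\PP^{2\gamma+1}$ by a line bundle of degree $2\gamma+1$. By (2.1),
the graph of $\varphi$ in $\PP^{2\gamma+1}\times M^*$ has one of finitely many
Hilbert polynomials. Smooth connected curves with these Hilbert polynomials which
meet $\PP^{2\gamma+1}\times M$ are parametrized by a scheme of finite type.
Divide it into finitely many smooth connected locally closed strata, over each of
which the reduced preimage of $M^*\setminus M$ in the universal curve is finite
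and \'etale. Over a stratum, the complement of this preimage is a locally trivial
topological fibre bundle. It carries the pull-back of the universal local system
on $M$. The coinvariants of this local system on the fibres are therefore
constant along the stratum, which proves the claim.

In particular, there is an integer $e=e(g,u,h)>0$ which kills the torsion
subgroup of $Q$.

{\it Step 4: descent to $\PP^1$.} The group $\pi_1(\pi^{-1}(U))$ maps onto
$\pi_1(C^\circ)$. Hence $\Gamma$ acts on $Q$, and $\Lambda_{\pi_1(U)}=Q_\Gamma$.
The dual of $Q_\Gamma\otimes\QQ$ is the space of invariants in first cohomology,
which is zero. Since $\Gamma$ is finite, also $(Q\otimes\QQ)^\Gamma=0$.

So for every $q\in Q$ the element $\sum_{\sigma\in\Gamma}\sigma q$ is torsion,
and it is killed by $e$. Its image in $Q_\Gamma$ is $d$ times the image of $q$.
Thus $ed_0$ kills $Q_\Gamma$. Finally, the principal polarization identifies
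$\Lambda$ with its dual, and therefore
$$
A(K)_{\rm tors}=(\Lambda\otimes\QQ/\ZZ)^{\pi_1(U)}\simeq\Hom(Q_\Gamma,\QQ/\ZZ).
$$
This group is killed by $ed_0$.
\end{pf}

\section*{3. Fibrations over a curve}

In this section $X$ is a Calabi--Yau threefold and $f$ is a fibration of $X$ over
a curve. The curve is $\PP^1$, because $H^1(\OO_X)=0$. Let $\Omega$ generate
$H^0(X,K_X)$, and let $Y\to X$ be a crepant terminal model. As $Y$ has isolated
singularities, the general fibre of $Y\to\PP^1$ is a smooth surface with trivial
canonical class. So the general fibre of $f$ is either a K3 surface with Du Val
singularities or an abelian surface.

Let $N$ be the least common multiple of the orders of the roots of unity of
degree at most $22$ over $\QQ$. The next lemma is a form of the bound on
denominators due to Fujino and Mori \cite{FM}.

\begin{stmt}{3.1. Lemma}
Every component of every fibre of $f$ has multiplicity at most $N$.
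\end{stmt}
\begin{pf}
Let $t$ be a local coordinate at $p\in\PP^1$. The log canonical threshold $c>0$
of $f^*p$ is the supremum of the numbers $b$ for which $|t|^{-2b}|\Omega|^2$ is
integrable near the fibre. If the fibre has a component of multiplicity $\mu$,
then $c\le1/\mu$. So it is enough to show that $Nc\in\ZZ$.

For small $t\ne0$ let $\omega_t=\Omega/dt$ be the induced $2$-form on the smooth
fibre $Y_t$, and $\|\omega_t\|$ its Hodge norm. By Fubini's theorem, the integral
in question is a constant times
$$
\int|t|^{-2b}\,\|\omega_t\|^2\,|dt|^2 .
$$
Since $b_2(Y_t)\le22$, the monodromy on $H^2(Y_t)$ becomes unipotent after the
substitution $t=s^N$. The section $\omega$ is algebraic, so by the regularity of
the Gauss--Manin connection it is meromorphic in the canonical extension. Write
$\omega=s^kv$, where $k\in\ZZ$ and $v$ is a holomorphic section of this extension
with $v(0)\ne0$. By Schmid's norm estimates \cite{Sch}, the norm $\|v\|$ lies
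between two powers of $-\log|s|$. Hence the integral converges for $b<1+k/N$ and
diverges for $b>1+k/N$. Thus $c=1+k/N$.
\end{pf}

\begin{stmt}{3.2. Lemma}
Suppose that the general fibre of $f$ is an abelian surface, and let
$A=\Pic^0(X_\eta)$. Then $h(A)\le2$ and $u(A)\le24$.
\end{stmt}
\begin{pf}
A polarization identifies the rational variation of Hodge structure of $A$ with
$R^1f_*\QQ$ over a dense open set. So we may compute with the latter. Take a
Galois cover $\pi:C\to\PP^1$, with group $\Gamma$, on which the local monodromies
are unipotent. In the notation of Section 2, put
$\mathcal G=\mathcal H/\mathcal F$. The polarization gives an equivariant
isomorphism $\mathcal G\simeq\mathcal F^\vee$, and so
$\deg\mathcal G=-|\Gamma|\,h(A)$.

The singularities of $X$ are rational, so $R^1f_*\OO_X$ can be computed on a
resolution. By \cite[Theorem 2.6]{Ko86} it is the graded piece ${\rm Gr}^0_F$ of
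the lower canonical extension, that is,
$$
R^1f_*\OO_X\simeq(\pi_*\mathcal G)^\Gamma .
$$
In particular it is locally free of rank $2$. We have $H^1(\OO_X)=0$, and
$H^2(\OO_X)=0$ by Serre duality. The Leray spectral sequence shows that
$R^1f_*\OO_X$ has no cohomology. Hence it is $\OO(-1)^{\oplus2}$.

For $p\in\PP^1$ choose a point of $C$ over $p$, with ramification index $e_p$ and
local coordinate $s$. Diagonalize the action of the stabilizer on $\mathcal G$
near this point. In a basis of eigenvectors $v_1,v_2$, the invariant sections are
generated by $s^{k_1}v_1$ and $s^{k_2}v_2$ with $0\le k_i<e_p$. Put
$a_p=(k_1+k_2)/e_p$. Comparing the degrees of
$\pi^*(\pi_*\mathcal G)^\Gamma\subset\mathcal G$, we obtain
$$
h(A)+\sum_p a_p=2. \eqno(3.1)
$$
In particular $h(A)\le2$.

The stabilizer acts on the fibre of $\mathcal H$ through the semisimple part of
the monodromy at $p$. Suppose that this monodromy is not unipotent. As
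$\mathcal F\simeq\mathcal G^\vee$, the action on the fibre of $\mathcal G$ is
then non-trivial, so some $k_i$ is positive. The number
$\exp(2\pi\sqrt{-1}\,k_i/e_p)$ is a root of unity of degree at most $4$ over
$\QQ$, so its order is at most $12$. Thus $a_p\ge1/12$. Since $h(A)\ge0$,
equation (3.1) gives $u(A)\le24$.
\end{pf}

\begin{stmt}{3.3. Proposition}
There is an absolute constant $m_1$ with the following property. If $D$ is a
divisor on $X$ with $D\sim_\QQ f^*H$ and $\deg H>0$, then $m_1D$ is linearly
equivalent to the pull-back of a very ample divisor on $\PP^1$.
\end{stmt}
\begin{pf}
We first bound the order of $D_\eta$. The map from $\Cl(X_\eta)$ to the class
group of the geometric generic fibre $F$ is injective, so we may work on $F$.

Let $F$ be a K3 surface with Du Val singularities. Its minimal resolution has at
most $19$ exceptional curves, so its local class groups have order at most $20$.
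Then $20!\,D|_F$ is a torsion Cartier divisor. It is trivial, because the Picard
group of a smooth K3 surface has no torsion.

Let $F$ be an abelian surface. Its N\'eron--Severi group has no torsion, so
$D_\eta$ defines a torsion point of $A(K)$, where $A=\Pic^0(X_\eta)$. By Lemmas
1.6 and 3.2, Proposition 2.1 applies, and $T(2,24,2)$ kills this point.

Thus $t_1D_\eta\sim0$ for $t_1=20!\,T(2,24,2)$. By Lemma 1.5 we have
$t_1D\sim f^*H'$, where $f^*H'$ has integer coefficients and $\deg H'>0$. By
Lemma 3.1 the divisor $N!\,H'$ has integer coefficients, and so it is very ample.
We take $m_1=N!\,t_1$.
\end{pf}

\section*{4. Fibrations over a surface}

Now let $f:X\to W$ be a fibration of a Calabi--Yau threefold over a surface. Its
generic fibre is a smooth curve of genus one. Let $J$ be the Jacobian of this
curve, an elliptic curve over $\CC(W)$. As before, $\Omega$ generates
$H^0(X,K_X)$.

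\begin{stmt}{4.1. Lemma}
A torsion point of $J(\CC(W))$ has order at most $12$.
\end{stmt}
\begin{pf}
Let the order be $t$. If the $j$-invariant is not constant, then $W$, and hence
$X$, dominates the modular curve $X_1(t)$. A resolution of $X$ has no holomorphic
$1$-forms, so $X_1(t)$ is rational. This forces $t\le12$.

If $j$ is constant, the monodromy acts by automorphisms of a fixed elliptic
curve. It is non-trivial by Lemma 1.6. So the point lies in the kernel of
$1-\zeta$ for an automorphism $\zeta\ne1$, and this kernel has order at most $4$.
\end{pf}

Let $C\subset W$ be a general very ample curve and $S=f^{-1}(C)$. The surface $S$
has Du Val singularities, and $K_S\sim f^*(C|_C)$. Its minimal resolution
$\tilde S\to C$ is therefore a relatively minimal elliptic surface whose
canonical class is the pull-back of a divisor on $C$. By Kodaira's canonical
bundle formula it has no multiple fibres, and by his list of singular fibres all
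components have multiplicity at most $6$ (see \cite[Ch.~V]{BHPV}). This gives

\begin{stmt}{4.2. Lemma}
Let $P$ be a prime divisor on $W$. Over the generic point of $P$, every component
of $f^*P$ has multiplicity at most $6$.
\end{stmt}

The next lemma is a version of the elliptic canonical bundle formula of Kodaira
and Nakayama \cite{Na}. We include a proof because we need the precise
denominator.

\begin{stmt}{4.3. Lemma}
There is a $\QQ$-divisor $B\ge0$ on $W$ such that $(W,B)$ is klt and
$12(K_W+B)\sim0$.
\end{stmt}
\begin{pf}
Write $\Omega=f^*\beta\wedge\alpha$, where $\beta$ is a rational $2$-form on $W$
and $\alpha$ is a regular differential on $X_\eta$. Let $c_4,\Delta\in\CC(W)$ be
the usual invariants of $(J,\alpha)$, of weights $4$ and $12$. Then
$$
\theta_0=\Delta\cdot\beta^{-12},\qquad \theta_1=c_4^3\cdot\beta^{-12}
$$
are rational sections of $-12K_W$ which do not depend on the choice of $\beta$.

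These sections have no poles. Indeed, let $P$ be a prime divisor on $W$, take $C$
as above, and choose $\beta$ to generate $K_W$ at a point of $C\cap P$. Near the
fibre over this point, $\alpha$ generates the relative canonical sheaf of
$\tilde S\to C$. The fibre is not multiple, so there is a local analytic section,
and $\alpha$ is the differential of a minimal Weierstrass equation. Hence $c_4$
and $\Delta$ are regular on $C$ at this point. As $C$ is general, they are
regular along $P$.

For a lattice $\Lambda\subset\CC$, the product
$$
{\rm area}(\CC/\Lambda)\cdot\bigl(|\Delta(\Lambda)|+|c_4(\Lambda)|^3\bigr)^{1/6}
$$
is invariant under scaling. It is a positive continuous function of $j$ and tends
to infinity at the cusp, so it has a positive lower bound. Integrating along the
fibres, we get
$$
\int_W\bigl(|\Delta|+|c_4|^3\bigr)^{-1/6}|\beta|^2\ \le\
{\rm const}\cdot\int_X|\Omega|^2\ <\ \infty. \eqno(4.1)
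$$

Let $\theta$ be a general linear combination of $\theta_0$ and $\theta_1$. Choose
a resolution $\mu:\tilde W\to W$ on which the divisor of $\theta$, regarded as a
rational section of $-12K_{\tilde W}$, is $G+R$, where the fixed part $G$ has
simple normal crossing support and $R$ is a general member of a free linear
system. We allow $R=0$, and $G$ may have negative coefficients. Locally on
$\tilde W$ the integrand in (4.1) is comparable to $|g|^{-1/6}$ times a smooth
volume form, where $g$ is an equation of $G$. So all coefficients of $G$ are less
than $12$.

Put $B=\frac1{12}\mu_*(G+R)$. It is effective because $\theta$ has no poles on
$W$. We have $12(K_W+B)\sim0$ and
$$
K_{\tilde W}+\tfrac1{12}(G+R)=\mu^*(K_W+B).
$$
The divisor $\frac1{12}(G+R)$ has simple normal crossing support and coefficients
less than $1$. Thus $(W,B)$ is klt.
\end{pf}

\begin{stmt}{4.4. Corollary}
There is an absolute constant $I$ such that $IP$ is Cartier for every divisor $P$
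on $W$.
\end{stmt}
\begin{pf}
Since $12(K_W+B)$ is Cartier and $(W,B)$ is klt, all log discrepancies are at
least $1/12$. Let $Y\to W$ be the minimal resolution and $K_Y+B_Y$ the pull-back
of $K_W+B$. Then $B_Y\ge0$. By Theorem 1.3 there are at most $\rho=\rho(1/12)$
exceptional curves. Each such curve $E$ is smooth and rational. If $b\le11/12$ is
its coefficient in $B_Y$, then
$$
-2=(K_Y+E)\cdot E\le\bigl(K_Y+B_Y+(1-b)E\bigr)\cdot E=(1-b)E^2 ,
$$
so $E^2\ge-24$. The singularities of $W$ are rational. Hence the order of a local
class group is at most the absolute value of the determinant of the intersection
matrix of the exceptional curves. By Hadamard's inequality this is at most
$24^\rho$. We take $I=(24^\rho)!$.
\end{pf}

\begin{stmt}{4.5. Proposition}
There is an absolute constant $m_2$ with the following property. If $D$ is a
divisor on $X$ with $D\sim_\QQ f^*H$ for an ample $\QQ$-divisor $H$, then $m_2D$
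is linearly equivalent to the pull-back of a very ample Cartier divisor on $W$.
\end{stmt}
\begin{pf}
The class of $D_\eta$ is a torsion point of $J(\CC(W))$, so $12!\,D_\eta\sim0$ by
Lemma 4.1. By Lemma 1.5 we have $12!\,D\sim f^*H'$, where $H'$ is ample and
$f^*H'$ has integer coefficients. By Lemma 4.2 the divisor $60H'$ has integer
coefficients, and by Corollary 4.4 the divisor $60IH'$ is Cartier.

Theorem 1.1, applied to the pair of Lemma 4.3, shows that the ample divisor
$H''=144\cdot60IH'$ is free. By Kawamata--Viehweg vanishing, $H^i(W,kH'')=0$ for
$i>0$ and $k>0$. So $3H''$ is $0$-regular with respect to $H''$, and $4H''$ is
very ample \cite[Example 1.8.22]{La}. We take $m_2=4\cdot144\cdot60I\cdot12!$.
\end{pf}

\section*{5. Proof of Theorems 1 and 2}

Put $m=960\,m_1m_2m_3$, where $m_1$, $m_2$, $m_3$ are the constants of 3.3, 4.5
and 1.2.

\begin{stmt}{5.1. Proposition}
Let $D$ be a semiample $\QQ$-Cartier divisor on a Calabi--Yau threefold $X$, with
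$\kappa(D)=1$ or $2$. Then $mD$ is Cartier, and $|mD|$ is free and defines the
Iitaka fibration of $D$.
\end{stmt}
\begin{pf}
Let $f:X\to Z$ be the fibration defined by a sufficiently divisible multiple of
$D$. Then $\dim Z=\kappa(D)$, and $D\sim_\QQ f^*H$ for an ample $\QQ$-divisor
$H$. By Proposition 3.3 or 4.5, the divisor $mD$ is linearly equivalent to the
pull-back of a very ample Cartier divisor on $Z$. As $f_*\OO_X=\OO_Z$, the system
$|mD|$ defines $f$ followed by an embedding.
\end{pf}

Let $L$ be as in Theorem 1. If $\kappa(L)=3$, then $|960L|$ is free by Theorem
1.1, and so is $|mL|$. If $\kappa(L)$ is $1$ or $2$, then $L$ is semiample by
Lemma 1.4 (i), and $|mL|$ is free by Proposition 5.1. This proves Theorem 1.

Let $D$ be as in Theorem 2. By Lemma 1.4 (ii) we may assume that $D$ is
semiample, since this changes none of the spaces $H^0(X,kD)$. If $\kappa(D)=3$,
then $|mD|$ defines a birational map by Theorem 1.2. In the other two cases
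Proposition 5.1 applies. This proves Theorem 2.

\end{document}
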